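\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\cn}{cn}
\allowdisplaybreaks[2]
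\title{Sharp divergence and broken branches for standing waves
of the cubic string}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study small standing waves of $u_{tt}-u_{xx}\pm u^3=0$ on
$[0,\pi]$ with Dirichlet conditions. We prove that their
Poincar\'e--Lindstedt series diverges and that the known Cantor
families cannot be completed to a continuous branch of smooth
standing waves. The $n$th coefficient of the series has size
$n!\rho^{-n}$ up to polynomial factors, where $\rho\approx2.127$ is the
distance from the real axis to the poles of the leading elliptic
profile. We compute the asymptotics of its dominant Fourier
coefficients, including the nonzero constant. For each large even $N$
there is a frequency window near $((N+1)/(N-1))^{\pm1}$ in which one
Fourier coefficient of the wave cannot vanish. At the two ends of the
window that coefficient has opposite signs, and its relative size is
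an explicit multiple of $N^{-1}e^{-\rho N}\log N$. No connected part of
the family crosses a window. Neither a genericity assumption nor a
Diophantine condition is used.
\end{abstract}

\section{Introduction}
Near an elliptic equilibrium of an analytic Hamiltonian system with
finitely many degrees of freedom, nondegenerate small oscillations lie
on analytic curves that end at the equilibrium. For nonlinear wave
equations the standard constructions give Cantor families instead.
Here we show that the curve does not exist for the basic completely
resonant example, the cubic string
\begin{equation}\label{eq:string}
 \omega^2u_{tt}-u_{xx}\pm u^3=0,\qquad u(t,0)=u(t,\pi)=0,\qquad
 u(t+2\pi,x)=u(t,x).
\end{equation}
Time has been rescaled, so that $\omega$ is the frequency. After division
by their amplitude, the small standing waves have a formal expansion
$\sum\mu^nv_n$ in a parameter $\mu\sim(\omega-1)/2$. In characteristic
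coordinates the first term is $v_0=p(\xi)+p(\eta)$, where $p$ is an
elliptic cosine with poles at $\pm\ii\rho$.

\paragraph{The first source of factorial growth.}
Write $\wh v_n(a,b)$ for the coefficient of $e^{\ii(a\xi+b\eta)}$ in
$v_n$. As $n\to\infty$ we prove, uniformly over even $a\ge(n-3)/\rho$,
\[
 \wh v_n(a,1)=(2\Theta+o(1))\,a^{n-3}e^{-\rho a}\log a .
\]
The constant $\Theta$ is the sum of the positive series
\eqref{eq:Theta}. Theorem~\ref{thm:late} adds a matching upper bound,
so the expansion has Gevrey order exactly one.

Each step of the recursion can raise the order of a pole by one.
This suggests factorial growth, but the most singular terms do not
produce it. They solve a linear equation whose potential $6/z^2$
is reflectionless, and their series stops after three terms.
In the harmonic $b=1$, which governs the growth, the series of the next
most singular terms also stops. The first infinite series in that
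harmonic appears one level further down. It carries a logarithm, and
the coefficient of the logarithm can be found in closed form.

\paragraph{Resonant windows and the breaking of the branch.}
Take the upper sign in \eqref{eq:string}. For even $N$ the mode
$\cos((N-1)t)\sin((N+1)x)$, which has index $(a,b)=(N,1)$, is resonant
near $\omega=(N+1)/(N-1)$. Truncating the series at its least term
leaves a force of size $2\Theta N^{-1}e^{-\rho N}\log N$ on this mode.
The response has opposite signs on the two sides of the resonance
and cannot vanish in between (Theorem~\ref{thm:window}).
Thus the family is disconnected at a sequence of frequencies tending
to $1$ (Corollary~\ref{cor:broken}).

A continuous branch would pass through every frequency in the window,
so we cannot discard frequencies with bad arithmetic. At those
frequencies infinitely many higher modes may be resonant. A Sobolev
bound makes them only polynomially small, while the force to be
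detected is exponentially small. We show that at least a fixed
multiple of $N$ such modes must interact to reach the index $(N,1)$
by a shorter route than from the origin. A weighted estimate then
makes their effect negligible.

\paragraph{Relation to earlier work.}
Small periodic solutions of the cubic wave equation were constructed
by Lidskii and Shulman~\cite{LS88} and by Bambusi and
Paleari~\cite{BP01} for a null set of frequencies. Gentile,
Mastropietro and Procesi~\cite{GMP05} and Berti and Bolle~\cite{BB06}
obtained Cantor sets of positive measure, as Craig and
Wayne~\cite{CW93} had done for nonresonant wave equations. These
constructions remove the resonant frequencies and do not describe
the solutions there. Khrustalev and Vernov~\cite{KV01} computed the
first terms of the formal series. Ficek and
Maliborski~\cite[Section~2]{FM1} continued the calculation and stated
the expectation that the series diverges. They also asked how the
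Cantor gaps are reflected in the set of all periodic solutions.
Their Galerkin computations~\cite{FM1,FM2}, which extend observations
of Arioli and Koch~\cite{AK17}, show a trunk interrupted by side
branches. We prove the divergence, and we prove that the trunk of the
full equation is interrupted infinitely often.

The link between complex singularities, late terms and exponentially
small effects is the principle of exponential
asymptotics~\cite{Dingle,CKA98}. For Klein--Gordon breathers on the
line, exponentially small obstructions were found formally by Segur
and Kruskal~\cite{SK87} and proved for generic nonlinearities by
Gomide, Guardia, Seara and Zeng~\cite{GGSZ}. Logarithms in pole
expansions of nonlinear wave equations are studied in~\cite{KL93}.
Closed recursions for the extremal terms of a filtered perturbation
series are used for Stokes waves by Berti, Corsi, Maspero and
Ventura~\cite{BCMV} and by He and Cao~\cite{HC26}. Their filtration is by
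Fourier bandwidth and ours is by pole order. The linear estimates
below use the separation of singular sites, as in~\cite{CW93}, and a
variable-slope form of the Combes--Thomas argument~\cite{CT73}.

\paragraph{Organization.}
Section~\ref{sec:statements} states the results.
Section~\ref{sec:series} constructs the series and its filtration.
Section~\ref{sec:late} computes the late terms, and
Section~\ref{sec:window} treats the resonant windows.
Section~\ref{sec:consequences} draws the consequences for branches and
checks the first coefficients directly. The appendices contain the
bounds that are uniform in the order and in the frequency.

\paragraph{Notation.}
For $k=(a,b)\in\mathbb R^2$ put $|k|=\max(|a|,|b|)$; distances refer to
this norm. For a function on $(\mathbb R/2\pi\Z)^2$ set
\[
 \|f\|=\sum_k|\wh f(k)|,\qquad
 \|f\|_{H^s}^2=\sum_k(1+|k|)^{2s}|\wh f(k)|^2 .
\]
The first norm is submultiplicative. The normalized mean is $\av f$,
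and $\av f_\eta$ is the mean in $\eta$ alone. We write
$D=-\ii\partial_\eta$ and use the same letter for a Fourier multiplier
and its symbol. Constants $C$ may change between lines. They do not
depend on the indices $n,N,k$ unless a subscript says so.
The relation $\asymp$ means that the ratio lies between two positive
constants.

\subsection{Model and conventions}
A \emph{standing wave} is a solution of \eqref{eq:string} in the span of
$\cos(\ell_1t)\sin(\ell_2x)$ with $\ell_1,\ell_2$ odd. This is the
class used in~\cite[Section~3]{FM1}. For $\pm(\omega^2-1)>0$, with the
sign of \eqref{eq:string}, put
\[
 u=\sqrt{2|\omega^2-1|}\;v,\qquad
 \mu=\frac{\omega^2-1}{2(\omega^2+1)},\qquad
 \xi=x-\frac\pi2+t,\qquad \eta=x-\frac\pi2-t .
\]
The equation becomes
\begin{equation}\label{eq:char}
 v_{\xi\eta}=\mu\,(v_{\xi\xi}+v_{\eta\eta}+2v^3),
\end{equation}
or equivalently
\begin{equation}\label{eq:fourier}
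 P_\mu v=2v^3,\qquad P_\mu(a,b)=a^2+b^2-ab/\mu .
\end{equation}
The indices are related by $\ell_1=a-b$ and $\ell_2=a+b$.
Let $\Lambda=\{(a,b)\in\Z^2:a+b\text{ odd}\}$. The \emph{orbit} of
$(a,b)\in\Lambda$ consists of the four points $\pm(a,b)$, $\pm(b,a)$.
Our class is the space $\X$ of functions with $\|v\|<\infty$ whose
Fourier coefficients are real, supported on $\Lambda$ and constant on
orbits. A product of three elements of $\X$ belongs to $\X$.
The change $(\mu,\eta)\mapsto(-\mu,-\eta)$ preserves \eqref{eq:char} and
$\X$, and it exchanges the two signs in \eqref{eq:string}.
We therefore take $\mu>0$.

\section{Divergence and broken branches}\label{sec:statements}
\subsection{The elliptic profile and the formal series}
A formal series $v=\sum_{n\ge0}\mu^nv_n$ solves \eqref{eq:char} when
$ab\,\wh v_0(a,b)=0$ and
\begin{equation}\label{eq:rec}
 ab\,\wh v_{n+1}=(a^2+b^2)\wh v_n-2\wh G_n,\qquad
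 G_n=\sum_{n_1+n_2+n_3=n}v_{n_1}v_{n_2}v_{n_3}.
\end{equation}
Thus $v_0=p(\xi)+p(\eta)$, and the case $n=b=0$ reads
\begin{equation}\label{eq:profile}
 -p''=2p^3+6\av{p^2}p .
\end{equation}
We use the solution of minimal period $2\pi$
from~\cite{KV01,BP01}; see also~\cite[Lemma~1]{FM1}. In the standard
notation for elliptic functions it is
\[
 p(\xi)=\frac{2\varkappa K}{\pi}\cn\Bigl(\frac{2K\xi}{\pi},\varkappa\Bigr),
 \qquad 6E=(7-8\varkappa^2)K,\qquad \varkappa\approx0.451 .
\]
Set $\rho=\pi K'/(2K)$. The classical Fourier series
\cite[Section~22.11]{DLMF} give
\begin{equation}\label{eq:phat}
 \wh p(a)=\sech\rho a\quad(a\text{ odd}),\qquad
 \wh{p^2}(a)=\frac a{\sinh\rho a}\quad(a\ne0\text{ even}),
\end{equation}
and $p$ has no even harmonics. By Lemma~\ref{lem:series}, the profile
determines a unique sequence of smooth $v_n\in\X$. We call
$\sum\mu^nv_n$ the Lindstedt series. Define
\begin{equation}\label{eq:Theta}
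 m=\av{6v_0^2}=12\av{p^2},\qquad
 \Theta=72\sum_{b=2,4,\dots}
   \frac{\sech\rho(b-1)-\sech\rho(b+1)}{\sinh\rho b}>0 .
\end{equation}
Numerically $m\approx1.33$ and $\Theta\approx0.47$. The proofs do not use
numerical values.

\subsection{Late terms}
\begin{theorem}[Sharp divergence]\label{thm:late}
For each fixed $n\ge6$, as $a\to+\infty$ through even integers,
\begin{equation}\label{eq:fixed-n}
 \wh v_n(a,1)\sim2\Theta\,\frac{n(n-1)}{(n-3)(n-4)}\,
             a^{n-3}e^{-\rho a}\log a .
\end{equation}
As $n\to\infty$, uniformly over even $a\ge(n-3)/\rho$,
\begin{equation}\label{eq:late}
 \wh v_n(a,1)=(2\Theta+o(1))\,a^{n-3}e^{-\rho a}\log a .
\end{equation}
Moreover $\max_k|\wh v_n(k)|\asymp n!\,\rho^{-n}n^{-7/2}\log n$ for large
$n$, and for every real $s$,
\[
 \lim_{n\to\infty}\bigl(\|v_n\|_{H^s}/n!\bigr)^{1/n}=1/\rho .
\]
In particular the Lindstedt series diverges in every Sobolev space
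for every $\mu\ne0$.
\end{theorem}

Corollary~\ref{cor:param} shows that another choice of amplitude
parameter does not restore convergence.

\subsection{Resonant windows and the trunk}
Given $s$, $\theta$ and $\mu_0$, define
\begin{align*}
 \mathcal S&=\{(\mu,v):0<\mu<\mu_0,\ v\in\X\text{ solves \eqref{eq:fourier}},\
          \|v\|_{H^s}\le1/\mu\},\\
 \mathcal T&=\{(\mu,v)\in\mathcal S:\|v-v_0\|\le\theta\},
\end{align*}
with the topology of $\mathbb R\times\X$. For small $\mu_0$, the set
$\mathcal S$ contains all standing waves in this frequency range with
$\|u\|_{H^s}\le1$. Borrowing the term of~\cite{FM2}, we call
$\mathcal T$ the trunk. For even $N\ge4$ put $k_N=(N,1)$ and
\[
 J_N=\{\mu:|P_\mu(k_N)-m|\le m/2\}=[\mu_N^-,\mu_N^+].
\]
In terms of the frequency, this window is
\[
 \omega^2=\frac{(N+1)^2-\varsigma}{(N-1)^2-\varsigma},\qquad
 \frac m2\le\varsigma\le\frac{3m}2 .
\]
It has length of order $N^{-3}$, and $1/\mu=N+O(1/N)$ on it.

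\begin{theorem}[Sign change without a zero]\label{thm:window}
There are $s\ge4$, $\theta>0$ and $\mu_0>0$ with the following property.
If $(\mu,v)\in\mathcal T$ and $\mu\in J_N$, then $\wh v(k_N)\ne0$.
If $\mu=\mu_N^\pm$, then $\mp\wh v(k_N)>0$ and
\begin{equation}\label{eq:ends}
 \wh v(k_N)=\mp\Bigl(\frac{4\Theta}m+o(1)\Bigr)\frac{\log N}N\,e^{-\rho N}
\end{equation}
as $N\to\infty$, uniformly in $v$.
\end{theorem}

\begin{corollary}[No continuous branch]\label{cor:broken}
After $\theta$ and $\mu_0$ are decreased, every connected component of
$\mathcal S$ that meets $\mathcal T$ lies in $\mathcal T$, and its
projection to the $\mu$ axis contains no window $J_N$. There are
infinitely many such components. In particular there is no continuous
curve of standing waves $(\omega,u)$, with $\omega\ne1$, that tends to
$(1,0)$ in $\mathbb R\times H^s$ and along which
$u/\sqrt{2|\omega^2-1|}\to v_0$ in $\X$.
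\end{corollary}

\begin{remark}
The index $s$ is an absolute constant that we do not optimize.
The results concern the class $\X$. They do not say that any frequency
is missing from the trunk. Nor do they exclude connections through
side branches that leave $\mathcal S$, such as those computed
in~\cite{FM1}.
\end{remark}

\section{The formal series and its complex singularities}\label{sec:series}
\subsection{The equation on the axes}
On even functions with only odd harmonics, define
\[
 Lh=-h''-6(p^2+\av{p^2})h-12\av{ph}p .
\]
This is the linearization of \eqref{eq:profile}. Its nondegeneracy is
known~\cite{BP01,GMP05}, and in our class it has a short proof.

\begin{lemma}\label{lem:L}
One has $0<m<2$, and $L$ has trivial kernel. Its inverse is bounded for
the $\ell^1$ and $\ell^\infty$ norms of the Fourier coefficients.
Its large finite sections have uniformly bounded inverses on $\ell^1$.
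\end{lemma}
\begin{proof}
The function $p$ has the sign of $\cos\xi$. Pairing \eqref{eq:profile}
with $\cos\xi$ gives $6\av{p^2}<1$, that is, $m<2$. Since $p$ is concave
on $[0,\pi/2]$, we have $\max p^2\le3\av{p^2}$. If $h$ is orthogonal to
$\cos\xi$, it follows that
\[
 \av{hLh}\ge\bigl(9-36\av{p^2}\bigr)\av{h^2}\ge3\av{h^2}.
\]
On the other hand $\av{pLp}=-4\av{p^4}-12\av{p^2}^2<0$. By the min--max
principle the first eigenvalue is negative and the second is positive.
The operator $(-\partial_\xi^2)^{-1}L$ differs from the identity by a
compact operator on both sequence spaces, and its kernel consists of
smooth functions. The Fredholm alternative gives the bounded inverse.
The compact part is the norm limit of its truncations in the output
index, which gives the last assertion.
\end{proof}

Remove from the strip $|\operatorname{Im}\xi|<2\rho$ the slits
$\{\operatorname{Re}\xi\in\pi\Z,\ |\operatorname{Im}\xi|\ge\rho\}$.
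The remaining domain is simply connected. Let $\mathscr F$ be the algebra
of $2\pi$-periodic holomorphic functions on it which, near the tip
$\xi_0$ of each slit, are polynomials in $\log(\xi-\xi_0)$ with
meromorphic coefficients. It contains $p$, whose poles in the strip are
simple and lie at the tips.

\begin{lemma}\label{lem:series}
There is a unique sequence of smooth $v_n\in\X$ that satisfies
\eqref{eq:rec} and starts with $v_0$. Each $v_n$ is a finite sum of
products $f(\xi)g(\eta)$ with $f,g\in\mathscr F$. Also $\av{v_1}_\eta=0$.
\end{lemma}
\begin{proof}
For $n\ge1$ write $v_n=v_n^\times+h_n(\xi)+h_n(\eta)$, where $v_n^\times$
has Fourier support in $\{ab\ne0\}$. Put $G_n^\circ=G_n-3v_0^2v_n$, which
involves only lower orders. The recursion at order $n-1$ determines
$v_n^\times$. At order $n$ and on the axis $b=0$ it reads
\begin{equation}\label{eq:axis}
 Lh_n=\av{6v_0^2v_n^\times+2G_n^\circ}_\eta .
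\end{equation}
Lemma~\ref{lem:L} determines $h_n$.

The algebra $\mathscr F$ is closed under differentiation and under
integration of functions of zero mean. Once the number $\av{ph_n}$ is
known, \eqref{eq:axis} is a linear differential equation with right
side in $\mathscr F$. At each tip $p^2\sim-(\xi-\xi_0)^{-2}$, so the tip
is a regular singular point with integer exponents $-2$ and $3$.
The method of Frobenius and variation of constants give
$h_n\in\mathscr F$. Finally, uniqueness and the symmetry
$(\mu,\eta)\mapsto(-\mu,-\eta)$ show that $v_1$ is odd in $\eta$.
\end{proof}

\subsection{Filtration by pole order}
The symmetries of $\X$ permute the four tips in a period. It suffices to
work at $\xi=-\ii\rho$, with the local variable $z=\rho-\ii\xi$.
By \eqref{eq:phat} and \eqref{eq:profile},
\begin{equation}\label{eq:laurent}
 v_0=z^{-1}+p(\eta)-\av{p^2}z+O(z^3).
\end{equation}
Put $v=z^{-1}+V$ and $y=\mu/z$. Equation \eqref{eq:char} becomes
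\begin{equation}\label{eq:local}
 \cL V=6yV^2+2\mu V^3-\mu D^2V,\qquad
 \cL=D\partial_z+\mu(\partial_z^2-6z^{-2}).
\end{equation}
We give the term $\mu^nz^j(\log z)^lf(\eta)$ the \emph{degree} $n+j$.
The operator $\cL$ lowers degrees by one and preserves each harmonic
$e^{\ii b\eta}$. Logarithms are ignored when we speak of the order of a
pole.

\begin{lemma}\label{lem:filtration}
Every term of $V$ has nonnegative degree. The homogeneous parts $V_d$
of degrees $d=0,1,2$ satisfy
\begin{equation}\label{eq:hierarchy}
 \cL V_0=0,\qquad \cL V_1=6yV_0^2,\qquad
 \cL V_2=12yV_0V_1+2\mu V_0^3-\mu D^2V_0 .
\end{equation}
\end{lemma}
\begin{proof}
Write $V=\sum\mu^nw_n$. We show by induction that $w_n$ has pole order at
most $n$. For $n=0$ this is \eqref{eq:laurent}. The coefficient of
$\mu^n$ in \eqref{eq:local} shows that $D\partial_zw_n$ has order at most
$n+1$. Hence $w_n-\av{w_n}_\eta$ has order at most $n$. Suppose that
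$\av{w_n}_\eta$ has order $j>n$. The mean of the coefficient of
$\mu^{n+1}$ shows that $(\partial_z^2-6z^{-2})\av{w_n}_\eta$ has order at
most $j+1$. This forces $j(j+1)=6$. Then $j=2$ and $n=1$, which
contradicts $\av{v_1}_\eta=0$. Collecting equal degrees in
\eqref{eq:local} gives \eqref{eq:hierarchy}.
\end{proof}

\section{Late terms of the series}\label{sec:late}
\subsection{Terminating solutions}
For $b\ne0$ and for a function $f(\eta)$ of zero mean, put
\[
 H_b=1-\frac{6y}b+\frac{12y^2}{b^2},\qquad
 H[f]=\sum_{b\ne0}\wh f(b)H_b\,e^{\ii b\eta}.
\]
On the harmonic $b$, direct differentiation gives
\begin{equation}\label{eq:Lyj}
 \mu\,\cL y^j=-jb\,y^{j+1}+(j+3)(j-2)\,y^{j+2}.
\end{equation}
Hence $\cL H[f]=0$. Differentiating this identity in $z$ gives
\begin{equation}\label{eq:shift}
 \cL\bigl(-\mu^2\partial_zH[f]\bigr)=12y^3H[f].
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $Z$ be a formal power series in $\mu$ that is homogeneous of degree
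$d\in\{0,1,2\}$. If $\cL Z=0$, then $Z=\mu^d(H[f]+cy^2)$ for a function
$f$ of zero mean and a constant $c$.
\end{lemma}
\begin{proof}
On a harmonic $b\ne0$, the coefficient of the lowest power of $\mu$ is
annihilated by $\partial_z$. It is constant, so that power is $\mu^d$.
Subtracting a multiple of $\mu^dH_b$ leaves a solution without this
power, which must vanish. On $b=0$ each coefficient is a combination of
$z^{-2}$ and $z^3$, and the second requires $d\ge3$.
\end{proof}

Let $\delta$ denote differentiation with respect to the symbol
$\log z$. It is a derivation that commutes with $\cL$.
From \eqref{eq:laurent}, \eqref{eq:hierarchy} and Lemma~\ref{lem:kernel},
\begin{equation}\label{eq:V0V1}
 V_0=H[p]+c_0y^2,\qquad \delta V_1=\mu\,(H[r]+c_1y^2).
\end{equation}
The second formula uses $\delta V_0=0$. The constants $c_0,c_1$ will not
be needed. The function $r$ is the coefficient of $\mu\log z$ in $V_1$.
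Since $V_1$ starts with $-\av{p^2}z$, the coefficient of $\mu/z$ in its
equation gives $Dr=6(p^2-\av{p^2})$. Thus $r$ has only even harmonics, and
\begin{equation}\label{eq:r}
 \wh r(b)=6/\sinh\rho b\qquad(b\ne0\text{ even}).
\end{equation}

The part of $6yV_0^2$ with odd harmonics in $\eta$ is $12c_0y^3H[p]$.
By \eqref{eq:shift} and Lemma~\ref{lem:kernel}, the corresponding part of
$V_1$ is
\begin{equation}\label{eq:V1odd}
 V_1^{\rm odd}=-c_0\mu^2\partial_zH[p]+\mu H[f]
\end{equation}
for some $f$. It contains no power of $\mu$ beyond the fourth.

\subsection{The first infinite series in the harmonic \texorpdfstring{$b=1$}{b=1}}
\begin{lemma}\label{lem:scalar}
Let $F=\sum_{j=0}^4F_jy^j$ have constant coefficients with $F_4=-2F_3$.
On the harmonic $b=1$, the equation $\cL Z=\mu yF$ has a solution
\[
 Z=\mu^2\Bigl(F_0H_1\log z+\sum_{j\ge1}\beta_jy^j\Bigr),\qquad
 \beta_j=-F_0\,(j+1)(j+2)(j-3)!\quad(j\ge4).
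\]
\end{lemma}
\begin{proof}
With a prime denoting $d/dy$,
\[
 \mu\,\cL(H_1\log z)=y\,(H_1-2y^2H_1'-yH_1)=y\,(1-7y+30y^2-60y^3).
\]
Let $e_j$ be the coefficients of the last bracket. Set $\beta_0=0$, and
let missing coefficients be zero. By \eqref{eq:Lyj} the equation is
equivalent to
\[
 -j\beta_j+(j+2)(j-3)\beta_{j-1}=F_j-F_0e_j\qquad(j\ge1).
\]
The cases $j=3$ and $j=4$ read $-3\beta_3=F_3+60F_0$ and
$-4\beta_4+6\beta_3=F_4$. Since $F_4=-2F_3$, they give $\beta_4=-30F_0$.
For $j\ge5$ we have $j\beta_j=(j+2)(j-3)\beta_{j-1}$, and the formula
follows by induction.
\end{proof}

\begin{proposition}\label{prop:local}
Fix $n$. As $z\to0$ in the slit domain, uniformly for
$|\operatorname{Im}\eta|\le1$, one has $v_n=O(|z|^{-n})$ if $n\ge1$, and
\[
 v_n=O(|z|^{1-n}),\qquad
 v_n^{\rm odd}=O\bigl(|z|^{2-n}\log(1/|z|)\bigr)\qquad\text{if }n\ge5 .
\]
If $n\ge6$, the coefficient of $e^{\ii\eta}$ in $v_n$ is
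\begin{equation}\label{eq:polar}
 \Theta\,n(n-1)(n-5)!\;z^{2-n}\log(1/z)+O(|z|^{2-n}).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:series} the local expansion of each $v_n$ converges,
so it suffices to identify its leading terms. By \eqref{eq:V0V1}, $V_0$
has no logarithm and stops at $\mu^2$, while the logarithms in $V_1$ stop
at $\mu^3$. This proves the two bounds on $v_n$. Applying $\delta$ to the
last equation in \eqref{eq:hierarchy} gives
\begin{equation}\label{eq:dV2}
 \cL\,\delta V_2=12\mu y\,(H[p]+c_0y^2)(H[r]+c_1y^2),\qquad
 \cL\,\delta^2V_2=0 .
\end{equation}
By Lemma~\ref{lem:kernel}, $\delta^2V_2$ stops at $\mu^4$.
Together with \eqref{eq:V1odd}, this proves the bound on $v_n^{\rm odd}$.

Take the harmonic $b=1$ in \eqref{eq:dV2}. The terms with $c_0$ do not
contribute, because they have even harmonics. By \eqref{eq:shift}, the
term $12c_1\mu y^3H[p]$ has a solution that stops at $\mu^5$. The remaining
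right side is $\mu yF$, where
\[
 F=12\sum_{b_1+b_2=1}\wh p(b_1)\,\wh r(b_2)\,H_{b_1}H_{b_2}.
\]
The coefficients of $y^3$ and $y^4$ in $H_{b_1}H_{b_2}$ are
\[
 -\frac{72(b_1+b_2)}{b_1^2b_2^2}\qquad\text{and}\qquad
 \frac{144}{b_1^2b_2^2}.
\]
Since $b_1+b_2=1$, we have $F_4=-2F_3$. Pairing $b_2$ with $-b_2$ and
using \eqref{eq:phat} and \eqref{eq:r} gives $F_0=\Theta$.
Lemma~\ref{lem:scalar} now applies, and the homogeneous solutions stop at
$\mu^4$. For $n\ge6$ the coefficient of $\mu^ne^{\ii\eta}$ in $\delta V_2$
is therefore $\beta_{n-2}z^{2-n}$. This is \eqref{eq:polar}.
\end{proof}

\subsection{From poles to Fourier coefficients}
We use the following transfer theorem~\cite[Theorems~VI.2, VI.3 and
VI.5]{FS09}. Let $f(w)$ be holomorphic in a disc of radius greater than
one, slit radially outwards from $w=\pm1$. Suppose that
$f=O(|1\mp w|^{-j}\log^l(1/|1\mp w|))$ at these points, with $j\ge1$.
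Then its Taylor coefficients are $O(a^{j-1}\log^la)$, uniformly in any
parameter for which the hypothesis is uniform. The coefficients of
$(1-w)^{-j}\log(1/(1-w))$ are asymptotic to $a^{j-1}\log a/(j-1)!$.

Apply this with $w=e^{-z}$ to the part of $v_n$ with $a\ge0$.
The part with $a<0$ is regular near $|w|=1$. With $\bar a=2+|a|$,
Proposition~\ref{prop:local} and the symmetry $k\mapsto-k$ give
\begin{equation}\label{eq:fixed-bounds}
 |\wh v_n(a,b)|\le C_n\,e^{-\rho|a|-|b|}\times
 \begin{cases}
  \bar a^{\,n-1},& n\ge1,\\
  \bar a^{\,n-2},& n\ge5,\\
  \bar a^{\,n-3}\log\bar a,& n\ge5,\ b\text{ odd}.
 \end{cases}
\end{equation}
Proposition~\ref{prop:uniform} in Appendix~\ref{app:uniform} makes these
bounds uniform in $n$. Its proof uses only \eqref{eq:fixed-bounds} and
the recursion.

\begin{proof}[Proof of Theorem~\ref{thm:late}]
The harmonic $b=1$ of $v_n$ is $\pi$-periodic in $\xi$, so the two tips
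$w=\pm1$ contribute equally for even $a$. Thus \eqref{eq:polar} gives
\eqref{eq:fixed-n}.

Let $a\ge(n-3)/\rho$ be even, and put
\[
 \gamma_i(a)=\frac{\wh v_i(a,1)}{(a+1/a)^i\,a^{-3}e^{-\rho a}\log a}.
\]
The recursion reads $\wh v_{i+1}(a,1)=(a+1/a)\wh v_i(a,1)-2\wh G_i(a,1)/a$.
For $n_0\le i<n$, estimate \eqref{eq:G-uniform} gives
$|\gamma_{i+1}(a)-\gamma_i(a)|\le Ci^{-2}$. Hence
$|\gamma_n(a)-\gamma_i(a)|\le C/i$. Fix $i$ and let $n\to\infty$, which
forces $a\to\infty$. By \eqref{eq:fixed-n}, $\gamma_i(a)$ tends to
$2\Theta+O(1/i)$. Since $i$ is arbitrary, $\gamma_n(a)\to2\Theta$
uniformly in $a$. Also $(1+a^{-2})^n\to1$ uniformly. This proves
\eqref{eq:late}.

Taking the least admissible $a$ and using Stirling's formula gives the
lower bound on $\max|\wh v_n|$, at an index of size $O(n)$. The upper
bound is \eqref{eq:real-uniform}. These two facts also show that
$\|v_n\|_{H^s}$ equals $n!\rho^{-n}$ up to polynomial factors.
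\end{proof}

\section{The resonant windows}\label{sec:window}
Throughout this section $N$ is large and even, and $\mu\in J_N$.
All estimates are uniform in $\mu$. Put
\[
 n=\lfloor\rho N\rfloor+2,\qquad \bar v=\sum_{i=0}^n\mu^iv_i,\qquad
 R=P_\mu\bar v-2\bar v^3,\qquad
 \eps_N=2\Theta\,\frac{\log N}N\,e^{-\rho N}.
\]
Since $\mu N=1+O(N^{-2})$, we have $(\mu N)^i=1+O(1/N)$ for $i\le n$.

\subsection{Truncation at the least term}
\begin{lemma}\label{lem:trunc}
One has $\|\bar v-v_0\|=o(1)$, $\wh{\bar v}(k_N)=o(\eps_N)$, and
\begin{equation}\label{eq:tail}
 \sum_{|k|\ge l}|\wh{\bar v}(k)|\le Ce^{-\rho l},\qquad
 \sum_{|k|\ge l}|\wh{\bar v^2}(k)|\le C(1+l)e^{-\rho l}
 \qquad(0\le l\le N).
\end{equation}
The residual satisfies
\begin{equation}\label{eq:residual}
 \wh R(k_N)=(1+o(1))\,\eps_N,\qquad
 |\wh R(k)|\le C\,\frac{1+|ab|}N\,\eps_N,\qquad
 \|R\|\le N^Ce^{-\rho N}.
\end{equation}
\end{lemma}
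\begin{proof}
The finitely many terms with $i<n_0$ obey the first bound in
\eqref{eq:tail} by \eqref{eq:phat} and \eqref{eq:fixed-bounds}, applied
at a point of each orbit with $|a|\ge|b|$. For $n_0\le i\le n$ put
$j=i-3\le\rho N-1$. Apply \eqref{eq:strip-uniform} with $\sigma=j/N$ at the
same points. There are $8l$ lattice points with $|k|=l$, so
\[
 \mu^i\sum_{|k|=l}|\wh v_i(k)|
 \le C\,\frac{l\log N}{jN^2}\,e^{-\rho l}\,e^{j(l/N-1)} .
\]
For $l\le N$, the sum over $j$ is at most $CN^{-1}(\log N)^2e^{-\rho l}$.
The sum over $j$ and all $l>N$ is at most
\[
 Ce^{-\rho N}\log N\sum_j\frac1{j(\rho N-j)}
 \le CN^{-1}(\log N)^2e^{-\rho N}.
\]
This proves the first bound in \eqref{eq:tail} and
$\|\bar v-v_0\|=o(1)$. The second bound follows by convolution.
At $k_N$, the terms with $i<n_0$ contribute $O(N^{-1}e^{-\rho N})$ by
\eqref{eq:fixed-bounds}. Each other term contributes $O(N^{-2}\eps_N)$ by
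\eqref{eq:strip-uniform} with $\sigma=j/N$. Hence
$\wh{\bar v}(k_N)=o(\eps_N)$.

By \eqref{eq:rec},
\[
 \wh R=\mu^nab\,\wh v_{n+1}-2\wh B,\qquad
 B=\sum_{\substack{n_1,n_2,n_3\le n\\ n_1+n_2+n_3>n}}
     \mu^{n_1+n_2+n_3}v_{n_1}v_{n_2}v_{n_3}.
\]
Since $N\ge(n-2)/\rho$, formula \eqref{eq:late} shows that the first term
equals $(1+o(1))\eps_N$ at $k_N$. By \eqref{eq:real-uniform} it is
bounded everywhere by $C|ab|N^{-1}\eps_Ne^{-\rho|k|/(n+1)}$.

To estimate $B$, put $t_i=i!\,(\mu/\rho)^i$. Then $t_{i'}\le Ct_i$ for
$i\le i'\le n$, and $t_n\asymp\sqrt Ne^{-\rho N}$. Order a triple so that
$n_1\ge n_2\ge n_3$, and let $q=\min(n_2+n_3,\lceil2n/3\rceil)$. We can lower
its entries to a triple with first entry $n-q$ and sum $n$. Hence
\[
 t_{n_1}t_{n_2}t_{n_3}\le Ct_n\binom nq^{-1}\le Ct_n(3/4)^q .
\]
At most $Cq^3$ triples have a given $q$, so these products sum to
$O(t_n)$. By \eqref{eq:real-uniform} we have $\mu^i\|v_i\|\le Ct_i$, and
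$\mu^{n_1}\max|\wh v_{n_1}|\le Ct_{n_1}N^{-7/2}\log N$ because $n_1>n/3$.
Thus $\|B\|\le Ct_n$ and $\max|\wh B|\le CN^{-2}\eps_N$.
This proves \eqref{eq:residual}.
\end{proof}

\subsection{A modified linearization}
Define $\lambda>1$ by $\lambda+1/\lambda=1/\mu$. Then $\lambda=N+O(1/N)$ and
\[
 P_\mu(a,b)=(a-\lambda b)(a-b/\lambda).
\]
Let $\cZ=\{(\lambda b,b),(b,\lambda b):b\in\Z\}$. Distinct points of $\cZ$
are at least $\lambda-1$ apart. The factorization, used when
$|a|\ge|b|$, and symmetry give
\begin{equation}\label{eq:symbol}
 |P_\mu(k)|\ge\tfrac12|k|\dist(k,\cZ)\ge\tfrac12\dist(k,\cZ)^2 .
\end{equation}
The resonant set is
\[
 \cR=\{k\in\Lambda:|k|\ge N/2,\ |P_\mu(k)-m|\le m/2\}.
\]
It contains the orbit of $k_N$. Let $\cR_\infty$ be the rest of $\cR$.
Fix $d\in\{m/2,-m/2\}$. Let $\wt P$ equal $m+d$ on $\cR$ and $P_\mu$
elsewhere, and set
\[
 \cA=\wt P-U,\qquad U=6\bar v^2 .
\]
Appendix~\ref{app:arith} proves two facts. First, there is a subadditive
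function $\phi$ on $\Z^2$, constant on orbits, with
\begin{equation}\label{eq:phi}
 0\le\phi(k)\le\min(|k|,N),\qquad \phi\le100\ \text{ on }\cR_\infty,\qquad
 \phi(k_N)=N .
\end{equation}
The norms $\|f\|_{(\alpha)}=\sum_k|\wh f(k)|e^{\alpha\phi(k)}$ are therefore
submultiplicative. Second, for $f\in\X$,
\begin{equation}\label{eq:inverse}
 \|\cA^{-1}f\|\le C\|f\|,\qquad
 \|\cA^{-1}f\|_{(\alpha)}\le N^C\|f\|_{(\alpha)}\quad(0\le\alpha\le\rho).
\end{equation}

\subsection{The forced mode}
\begin{proposition}\label{prop:forced}
There are $s\ge4$ and $\theta>0$ with the following property. Let
$v\in\X$ satisfy $\|v-v_0\|\le\theta$ and $\|v\|_{H^s}\le1/\mu$. Suppose
that \eqref{eq:fourier} holds at all indices outside the orbit of $k_N$,
and that $(m+d)\wh v(k_N)=2\wh{v^3}(k_N)$. Then, uniformly in $v$,
\[
 d\,\wh v(k_N)=-(1+o(1))\,\eps_N .
\]
\end{proposition}
\begin{proof}
The difference $h=v-\bar v$ solves
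\[
 \cA h=-\wt R+f+Q(h),\qquad Q(h)=6\bar vh^2+2h^3 .
\]
Here $\wt R=R+(\wt P-P_\mu)\bar v$, and $f$ is the part of
$(\wt P-P_\mu)v$ supported on $\cR_\infty$. By Lemma~\ref{lem:arith}, the
points of $\cR_\infty$ have $|k|\ge N^2/25$. The Sobolev bound and the
Cauchy--Schwarz inequality give
$\|f\|_{(\rho)}\le C_sN^{3-2s}\le N^{-s}$ for large $N$.
By Lemma~\ref{lem:trunc}, $\wt R$ satisfies the first and third
estimates in \eqref{eq:residual}, and it equals $R$ outside $\cR$. Split
\[
 h=h_1+h_2,\qquad h_1=-\cA^{-1}\wt R,\qquad h_2=\cA^{-1}(f+Q(h)).
\]
Then $\|h_1\|\le N^Ce^{-\rho N}$.

\emph{The response to the residual.}
Put $\varrho(k)=\min(|k-k_N|,N)$ and
\[
 M=\sup_{k\ne k_N}e^{-\rho\varrho(k)/2}|\wh h_1(k)| .
\]
The indices with $|k-k_N|>N/2$ contribute $o(\eps_N)$ to this supremum.
For $0<|k-k_N|\le N/2$, estimate \eqref{eq:symbol} gives
$|P_\mu(k)|\ge N/8$, and \eqref{eq:residual} gives
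$|\wh R(k)|\le C(1+\varrho(k))\eps_N$. By \eqref{eq:tail}, multiplication
by $U$ is uniformly bounded for the weight in $M$. The equation for $h_1$
at these indices therefore gives
\[
 M\le\frac CN\bigl(\eps_N+M+|\wh h_1(k_N)|\bigr)+o(\eps_N).
\]
Since $\av U=m+o(1)$, the equation at $k_N$ gives
\[
 (d+o(1))\,\wh h_1(k_N)=-(1+o(1))\,\eps_N+O(M).
\]
Together these imply $d\,\wh h_1(k_N)=-(1+o(1))\eps_N$.

\emph{The higher resonances.}
We have $\|h\|\le2\theta$ and $\|h\|\le C(N^{-s}+\|h\|^2)$. For a
sufficiently small absolute $\theta$, it follows that
$\|h\|+\|h_2\|\le CN^{-s}$. Since $\phi\le N$,
\[
 \|Q(h)-Q(h_2)\|_{(\alpha)}
 \le Ce^{\rho N}\|h_1\|\,(\|h\|+\|h_2\|)\le N^{C-s}.
\]
Also $\|\bar v\|_{(\alpha)}\le CN$ by \eqref{eq:tail} and \eqref{eq:phi}.
Put $Y(\alpha)=\|h_2\|_{(\alpha)}$. By \eqref{eq:inverse} there is an
exponent $C_0\ge1$, independent of $s$, such that for large $N$,
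\[
 Y(\alpha)\le N^{C_0}\bigl(N^{-s}+Y(\alpha)^2+Y(\alpha)^3\bigr),
 \qquad0\le\alpha\le\rho .
\]
Fix $s=2C_0+4$. This inequality excludes the value $2N^{C_0-s}$.
The function $Y$ is continuous because $\phi$ is bounded, and $Y(0)$ is
below that value. Hence $Y(\rho)\le N^{-2}$. Since $\phi(k_N)=N$, we obtain
$|\wh h_2(k_N)|\le N^{-2}e^{-\rho N}=o(\eps_N)$. Adding
$\wh{\bar v}(k_N)=o(\eps_N)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
Take $s,\theta$ from Proposition~\ref{prop:forced}, and take $\mu_0$ so
small that only large $N$ occur. At $\mu=\mu_N^\pm$ we have
$P_\mu(k_N)=m\pm m/2$. The proposition applies with $d=\pm m/2$ and gives
\eqref{eq:ends}. Now let $\mu\in J_N$ be arbitrary and suppose that
$\wh v(k_N)=0$. Then $\wh{v^3}(k_N)=0$ by \eqref{eq:fourier}, so the
hypothesis of the proposition holds with $d=m/2$. Its conclusion
contradicts $\wh v(k_N)=0$.
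\end{proof}

\section{Consequences for branches and amplitude expansions}
\label{sec:consequences}
\subsection{Components of the trunk}
\begin{proof}[Proof of Corollary~\ref{cor:broken}]
Let $(\mu,v)\in\mathcal T$. The indices with $|k|\ge1/(2\mu)$ contribute
$O(\mu^{s-2})$ to $\|v\|$. At the other indices with $ab\ne0$,
\[
 |P_\mu(k)|\ge1/\mu-|a/b+b/a|\ge1/(3\mu).
\]
Hence the part of $v$ off the axes has norm $O(\mu)$. Write the remaining
part as $v_0+h(\xi)+h(\eta)$. The equation on the axes gives
$\|Lh\|\le C(\mu+\|h\|^2)$. By Lemma~\ref{lem:L}, $\|v-v_0\|\le C\mu$ if
$\theta$ is small. When $C\mu_0<\theta$, the trunk is therefore open and
closed in $\mathcal S$.

For each window contained in $(0,\mu_0)$, consider the two sets
\begin{align*}
 &\{(\mu,v)\in\mathcal T:\mu\le\mu_N^-,\text{ or }\mu\in J_N
        \text{ and }\wh v(k_N)\ge0\},\\
 &\{(\mu,v)\in\mathcal T:\mu\ge\mu_N^+,\text{ or }\mu\in J_N
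        \text{ and }\wh v(k_N)\le0\}.
\end{align*}
They are closed and cover $\mathcal T$. By Theorem~\ref{thm:window} they
are disjoint. A connected subset of $\mathcal T$ lies in one of them, so
its projection does not contain $J_N$. The windows accumulate at zero,
and each component is thus bounded away from $\mu=0$. The end of a curve
as in the statement would be a connected subset of $\mathcal T$ that is
not bounded away from $\mu=0$.

It remains to note that $\mathcal T$ has points with arbitrarily small
$\mu$. We recall the argument of~\cite{BP01}. Let
$\lambda-(\sqrt5-1)/2$ be a large integer. For $|a|\ge|b|>0$ one has
$|a-\lambda b|\ge1/(C|b|)$, and either $|a|$ or $|a-\lambda b|$ is at least
$\lambda|b|/2$. So $|P_\mu|\ge1/(C\mu)$ off the axes.
Lemma~\ref{lem:L} also holds with polynomial weights, by the same proof.
The contraction principle in the algebra with norm
$\sum(1+|k|)^s|\wh v(k)|$ then gives a solution $v=v_0+O(\mu)$.
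\end{proof}

Consecutive windows are $O(N^{-2})$ apart. A component of the trunk
through the frequency $\omega$ therefore spans a frequency interval of
length $O((\omega-1)^2)$.

\subsection{Other amplitude parameters}
The expansions in~\cite{KV01,FM1} use an amplitude as the parameter and
expand the frequency as well.

\begin{corollary}\label{cor:param}
Let $u=\sum_{i\ge0}\epsilon^{2i+1}u_i$ and
$\omega=1+\sum_{i\ge1}\omega_i\epsilon^{2i}$ solve \eqref{eq:string}
formally, with smooth $u_i\in\X$ and with $u_0$ a positive multiple of
$v_0$. Then the series for $u$ has radius of convergence zero in $L^3$.
\end{corollary}
\begin{proof}
Suppose that it converges near zero. The equation at the index $(1,0)$
is $(\omega^2-1)\wh u(1,0)=\pm\wh{u^3}(1,0)$. By \eqref{eq:profile},
$2\wh{v_0^3}(1,0)=\wh v_0(1,0)\ne0$. Thus $\mu$ is an analytic function of
$\epsilon^2$ with nonzero derivative at zero. Then
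$u/\sqrt{\pm2(\omega^2-1)}$ is an $L^3$-valued analytic function of $\mu$
with value $v_0$ at zero. By Lemma~\ref{lem:series} its Taylor series is
the Lindstedt series. This contradicts Theorem~\ref{thm:late}.
\end{proof}

\subsection{Coefficient checks in Fourier variables}
The two inputs of $\Theta$ can be checked without the local expansion.
For odd $a$ and even $b\ne0$, formulas \eqref{eq:rec} and \eqref{eq:phat}
give exactly
\[
 \wh v_1(a,b)=\wh v_1(b,a)=-\frac6{a\cosh\rho a\,\sinh\rho b}.
\]
As $a\to+\infty$ this is asymptotic to $-2\wh r(b)e^{-\rho a}/a$, the
transform of the term $r\log z$ in \eqref{eq:V0V1}. As $b\to+\infty$ it is
asymptotic to $-12\wh p(a)e^{-\rho b}/a$. After the indices are exchanged,
this is the transform of the term $-6z^{-1}D^{-1}p$ coming from $H[p]$.
The two leading singular coefficients of $v_1$ thus agree with those
used in Section~\ref{sec:late}.

\appendix
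\section{Bounds uniform in the order}\label{app:uniform}
Fix $n_0\ge6$ with $(n_0-3)/\rho\ge3$. For $n\ge n_0$ write $j=n-3$, and
for $0<\sigma\le\rho$ put
\[
 A=A_n(a)=\max(|a|,j/\rho),\qquad T_n(a)=A^je^{-\rho A}\log A,\qquad
 W_n(\sigma)=\Bigl(\frac j{e\sigma}\Bigr)^j\log\frac j\sigma .
\]
Stirling's formula gives
\begin{equation}\label{eq:stirling}
 W_n(\sigma)\asymp n!\,n^{-7/2}\sigma^{3-n}\log(j/\sigma).
\end{equation}
Let $\chi(b)$ be $1$ for even $b$ and $0$ for odd $b$. Define
\[
 w_\sigma(k)=\sigma^{\chi(b)}e^{(\rho-\sigma)|a|},\qquad
 [f]_\sigma=\sup_kw_\sigma(k)|\wh f(k)|,\qquad
 \|f\|_\sigma=\sum_kw_\sigma(k)|\wh f(k)| .
\]
The factor $\sigma^{\chi(b)}$ records that the even harmonics are allowed
one more pole order than the odd ones.

\begin{proposition}\label{prop:uniform}
For $n\ge n_0$ and $0<\sigma\le\rho$,
\begin{gather}
 [v_n]_\sigma\le CW_n(\sigma),\label{eq:strip-uniform}\\
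 |\wh G_n(a,1)|\le Cn^{-2}a^{n-1}e^{-\rho a}\log a
      \qquad(a\ge j/\rho),\label{eq:G-uniform}\\
 |\wh v_n(k)|\le Cn!\,\rho^{-n}n^{-7/2}(\log n)\,e^{-\rho|k|/n},\qquad
 \|v_n\|\le Cn!\,\rho^{-n}.\label{eq:real-uniform}
\end{gather}
The last bound holds for all $n\ge0$.
\end{proposition}
\begin{proof}
\emph{Norms.}
For $f\in\X$ set
\[
 |f|_n=\sup_{|b|\le2|a|}\,(j/A)^{\chi(b)}\,|\wh f(a,b)|/T_n(a).
\]
At $\sigma=j/A$ one has $T_n(a)=W_n(\sigma)e^{-(\rho-\sigma)|a|}$, so
\begin{equation}\label{eq:pointwise}
 (j/A)^{\chi(b)}|\wh f(k)|/T_n(a)\le[f]_\sigma/W_n(\sigma)
 \qquad(\sigma=j/A).
\end{equation}
Conversely, take any $\sigma$ and put $\vartheta=\sigma A/j$.
For $|b|\le2|a|$,
\begin{equation}\label{eq:converse}
 w_\sigma(k)|\wh f(k)|
 \le|f|_nW_n(\sigma)(1+\vartheta)^2(\vartheta e^{1-\vartheta})^j
 \le C|f|_nW_n(\sigma)e^{-\sigma|a|/j}.
\end{equation}
For $|b|>2|a|$ we use $\wh f(a,b)=\wh f(b,a)$ and
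$w_\sigma(a,b)\le Cw_{\sigma'}(b,a)$, where $\sigma'=(\rho+\sigma)/2$.
Since $W_n$ is decreasing, \eqref{eq:converse} and \eqref{eq:stirling} give
\begin{equation}\label{eq:norms}
 [f]_\sigma\le C|f|_nW_n(\sigma),\qquad
 \|f\|_\sigma\le C|f|_n(j/\sigma)^2W_n(\sigma)\le C|f|_n\,n!\,\sigma^{-n}.
\end{equation}
The difference $\chi(b_1+b_2+b_3)-\chi(b_1)-\chi(b_2)-\chi(b_3)$ is $0$ or
$-2$. Hence
\begin{equation}\label{eq:product}
 [f_1f_2f_3]_\sigma\le C\sigma^{-2}[f_1]_\sigma\|f_2\|_\sigma\|f_3\|_\sigma .
\end{equation}

Put $\nu_n=|v_n|_n$ and $\nu_n^\times=|v_n^\times|_n$ for $n\ge n_0$, and
$\nu_n=1$ for $n<n_0$. These numbers are finite by
\eqref{eq:fixed-bounds}. By \eqref{eq:phat}, \eqref{eq:fixed-bounds} and
\eqref{eq:norms}, $\|v_n\|_\sigma\le C\nu_nn!\sigma^{-n}$ for every
$n\ge0$. Let
\[
 S_n=\sum_{\substack{n_1+n_2+n_3=n\\ n_1,n_2,n_3<n}}
      \frac{n_1!\,n_2!\,n_3!}{n!}\,\nu_{n_1}\nu_{n_2}\nu_{n_3}.
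\]
For $n\ge3n_0$, apply \eqref{eq:product} with the largest index in the
first position. That index is at least $n/3$, so \eqref{eq:stirling} gives
\begin{equation}\label{eq:G}
 [G_n^\circ]_\sigma\le C\sigma^{-2}W_n(\sigma)S_n,\qquad
 [G_n]_\sigma\le C\sigma^{-2}W_n(\sigma)(\nu_n+S_n).
\end{equation}

\emph{The axes.}
We have $a^2\wh v_n(a,0)=2\wh G_n(a,0)$. By \eqref{eq:pointwise} and
\eqref{eq:G}, this index contributes at most
$C(a^{-2}+n^{-2})(\nu_n+S_n)$ to $\nu_n$. Fix $a_0$ so that the factor is
at most $1/2$ for $|a|\ge a_0$ and large $n$. For $|a|<a_0$ and large
$n$ we have $T_n(a)=W_n(\rho)$. Equation \eqref{eq:axis}, the
$\ell^\infty$ bound in Lemma~\ref{lem:L} and
\eqref{eq:norms}--\eqref{eq:G} at $\sigma=\rho$ give
$|\wh v_n(a,0)|\le CW_n(\rho)(\nu_n^\times+S_n)$. Thus for large $n$,
\begin{equation}\label{eq:nu-axis}
 \nu_n\le C(\nu_n^\times+S_n).
\end{equation}

\emph{The step off the axes.}
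The function $x^{j+1}e^{-\rho x}\log x$ increases on $[1,(j+1)/\rho]$, so
$AT_n(a)\le T_{n+1}(a)$. By \eqref{eq:rec}, an index with
$0<|b|\le2|a|$ contributes to $\nu_{n+1}^\times$ at most
\[
 \frac{(1+1/j)^{\chi(b)}}A\Bigl|\frac ab+\frac ba\Bigr|\,\nu_n^\times
 +\frac{CA}{j^2|a|}(\nu_n+S_n).
\]
If $|b|=1$ and $|a|\ge A/2$, the two coefficients are at most
$1+Cn^{-2}$ and $Cn^{-2}$. In all other cases $|a/b+b/a|\le A/2+2$, and the
coefficients are at most $3/4$ and $C/n$ for large $n$.
With \eqref{eq:nu-axis} this gives
$\nu_{n+1}^\times\le(1+Cn^{-2})\nu_n^\times+CS_n/n$. Consequently
\begin{equation}\label{eq:nu}
 \nu_n\le C\Bigl(1+S_n+\sum_{1\le i<n}S_i/i\Bigr)\qquad(n\ge1).
\end{equation}

\emph{Boundedness of $\nu_n$.}
By \eqref{eq:nu}, the series $\sum_{n\ge1}\nu_n\zeta^n$ is majorized by
the analytic solution of $(1-\zeta)X=C(\zeta+3X^2+X^3)$ with $X(0)=0$.
So $\nu_n\le C\beta^n$ for some $\beta\ge1$. We improve $\beta$, allowing
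the constants to depend on it. In a term of $S_n$, let $n-q$ be the
largest index. Then $1\le q\le2n/3$, and the multinomial coefficient is at
least $(n/q)^q$. Hence
\[
 S_n\le C\sum_{1\le q\le2n/3}(q+1)(\beta q/n)^q\,\nu_{n-q}.
\]
The terms with $q\le n/(2\beta)$ sum to at most
$Cn^{-1}\max_{i<n}\nu_i$. The others sum to at most
$Cn^2\beta^n(2/3)^{n/(2\beta)}\le C(\beta-1/6)^n$. Here we used that
$\beta-\beta(2/3)^{1/(2\beta)}$ is increasing in $\beta$ and exceeds $1/6$
at $\beta=1$. Insert these bounds in \eqref{eq:nu}. The discrete Gronwall
inequality, with the summable kernel $i^{-2}$, gives
\[
 \max_{i\le n}\nu_i\le C\sum_{i=0}^n(\beta-1/6)^i .
\]
If $\beta<7/6$, the sequence is bounded. Otherwise we may replace
$\beta$ by $\beta-1/7$. After finitely many steps $\nu_n$ is bounded, and
then so is $S_n$. The assertions follow from
\eqref{eq:stirling}--\eqref{eq:G}, with $\sigma=\rho$ for
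\eqref{eq:real-uniform}.
\end{proof}

\section{Separation of resonances and weighted inverse bounds}
\label{app:arith}
We keep the notation of Section~\ref{sec:window}. The only information
used about the frequency is $\mu\in J_N$.

\subsection{Sums of resonant indices}
\begin{lemma}\label{lem:arith}
Every point of $\cR_\infty$ has $|k|\ge N^2/25$. A sum of at most $N/100$
points of $\cR_\infty$ is either zero or has norm at least $N^2/100$.
Consequently there is a subadditive function $\phi$, constant on orbits,
that satisfies \eqref{eq:phi}.
\end{lemma}
\begin{proof}
Let $\mathcal Q$ be the set of nonzero $k\in\Z^2$ with $|a|\ge|b|$ and
$|P_\mu(k)|\le3$. Since $m<2$, it contains $(1,0)$, $k_N$ and the points
of $\cR$ with $|a|\ge|b|$. On $\mathcal Q$ we have
$|a-b/\lambda|\le2|k|$ and $|a-\lambda b|\le6/|k|$. For two points
$k,k'\in\mathcal Q$ use the identity
\[
 (a-\lambda b)(a'-b'/\lambda)-(a'-\lambda b')(a-b/\lambda)
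   =(\lambda-1/\lambda)(ab'-a'b).
\]
If they are not parallel and $|k|\ge|k'|$, it gives
\begin{equation}\label{eq:ratio}
 |k|\ge(N/25)\,|k'| .
\end{equation}
Compare a point of $\mathcal Q$ first with $(1,0)$ and then with $k_N$.
If it is parallel to neither, \eqref{eq:ratio} shows that its norm is at
least $N^2/25$. No point of $\cR_\infty$ is parallel to either vector,
since $P_\mu(a,0)=a^2$ and $P_\mu(qk_N)\ge2m$ for $|q|\ge2$. This proves the
first assertion.

Consider the lines through the origin that meet
$\cR_\infty\cap\mathcal Q$. On each, the points of $\mathcal Q$ are
$\pm k_0,\dots,\pm q_0k_0$ for a primitive vector $k_0$ with
$|k_0|\ge N^2/25$. Each line has slope at most $2/N$ in modulus.
Consecutive multiples of $k_0$ differ in norm by a factor of at most two.
By \eqref{eq:ratio}, the lines can therefore be ordered so that every such
norm on a later line is at least $N/25$ times every such norm on an
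earlier line.

In a sum of at most $N/100$ points of $\cR_\infty\cap\mathcal Q$, group the
terms by lines. If some group has nonzero sum, let $k_*$ be the sum of the
last such group. The earlier terms have total norm at most $|k_*|/4$.
So the whole sum is zero, or has norm at least $N^2/50$ and satisfies
$|b|\le|a|/2$. The same holds for the other points of $\cR_\infty$ with
$a$ and $b$ exchanged. When we add one sum of each type, the result has
at least half the larger of the two norms. This proves the second
assertion.

Define
\[
 \phi(k)=\min\Bigl\{N,\ \inf\bigl(|k-k^{(1)}-\dots-k^{(q)}|+100q\bigr)\Bigr\},
\]
where the infimum is over $q\ge0$ and $k^{(1)},\dots,k^{(q)}\in\cR_\infty$.
This function is subadditive and constant on orbits, and it has the first
two properties in \eqref{eq:phi}. If $q\le N/100$, the sum of the
$k^{(i)}$ is at distance at least $N$ from $k_N$. Hence $\phi(k_N)=N$.
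\end{proof}

\subsection{Decay of the inverse at the sharp rate}
\begin{proposition}\label{prop:inverse}
The operator $\cA$, with domain $\{f\in\X:\wt Pf\in\X\}$, is invertible
and satisfies \eqref{eq:inverse}.
\end{proposition}
\begin{proof}
\emph{The unweighted bound.}
Split $\Lambda$ into
\[
 \Lambda_0=\{|k|<N/2,\ ab=0\},\qquad
 \Lambda_1=\{|k|\ge N/2,\ |\wt P(k)|\le\sqrt N\},
\]
and the complement $\Lambda_2$. If $|k|<N/2$ and $ab\ne0$, then
$|P_\mu(k)|\ge N/3$. So $|\wt P|>\sqrt N$ on $\Lambda_2$, and the block of
$\cA$ there has an inverse of norm $O(N^{-1/2})$.
By \eqref{eq:symbol}, each point of $\Lambda_1$ lies within $4/\sqrt N$ of
$\cZ\setminus\{0\}$. Such points are at least $N/3$ from each other and
from $\Lambda_0$. By Lemma~\ref{lem:trunc}, the block of $\cA$ on
$\Lambda_0\cup\Lambda_1$ is, up to an error $o(1)$, the direct sum of a
finite section of $L$ and the multiplier $\wt P-m$. By construction
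$|\wt P-m|\ge m/2$ on $\Lambda_1$. Lemma~\ref{lem:L} and the Schur
complement formula give $\|\cA^{-1}\|\le C$. Since
$\wt P\cA^{-1}=1+U\cA^{-1}$, we also have
\begin{equation}\label{eq:graph}
 \bigl\|(1+|\wt P|)\cA^{-1}\bigr\|\le C .
\end{equation}

\emph{A weight of variable slope.}
Fix an orbit $\mathcal O$ and put $\varrho(k)=\min(\dist(k,\mathcal O),N)$.
Since $\cZ$ is $(\lambda-1)$-separated, the set $\varrho(\cZ)$ has bounded
cardinality. For $0\le x\le N$ let $\tau(x)=\dist(x,\varrho(\cZ))$. Then
$\tau(\varrho(k))\le\dist(k,\cZ)$, and \eqref{eq:symbol} gives
\begin{equation}\label{eq:gain}
 1+\tau(\varrho(k))^2\le C\,(1+|\wt P(k)|).
\end{equation}
For a constant $\gamma\ge8$ to be fixed below, set
\[
 \psi(k)=\int_0^{\varrho(k)}\Bigl(\rho-\frac\gamma{\tau(x)}\Bigr)_+dx .
\]
This function is bounded, constant on orbits and zero on $\mathcal O$.
It satisfies $\psi\ge\rho\varrho-C\gamma\log N$. Write
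$e^\psi\cA e^{-\psi}=\cA-\mathcal E$. The column of $\mathcal E$ at $k$ has
$\ell^1$ norm at most
\[
 \Sigma(k)=\sum_{k'}|\wh U(k')|\,\bigl|e^{\psi(k+k')-\psi(k)}-1\bigr| .
\]
Put $\tau=\tau(\varrho(k))$, $\tau_1=\max(\tau,\gamma/\rho)$ and
$l=\min(|k'|,N)$. Both $\varrho$ and $\tau(\cdot)$ are $1$-Lipschitz, so
\[
 |\psi(k+k')-\psi(k)|\le\int_0^l\Bigl(\rho-\frac\gamma{\tau_1+x}\Bigr)dx
   =\rho l-\gamma\log(1+l/\tau_1).
\]
By \eqref{eq:tail},
\[
 \Sigma(k)\le C\sum_{l\ge1}(1+l)(1+l/\tau_1)^{-\gamma}\le C\tau_1^2/\gamma^2,
\]
with $C$ independent of $\gamma$. If $\tau\ge\gamma/(2\rho)$, then
$\tau_1\le2\tau$. If $\tau<\gamma/(2\rho)$, the integrand in $\psi$ vanishes
within distance $\gamma/(2\rho)$ of $\varrho(k)$. Only the terms with
$l>\tau_1/2$ then occur, and $\Sigma(k)\le C(2/3)^{\gamma/2}$.
In both cases \eqref{eq:gain} gives
\[
 \Sigma(k)\le C\gamma^{-2}(1+|\wt P(k)|).
\]
By \eqref{eq:graph}, we can fix $\gamma$, independently of $N$ and
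$\mathcal O$, so that $\|\mathcal E\cA^{-1}\|\le1/2$. Then
$\|e^\psi\cA^{-1}e^{-\psi}\|\le C$.

If $f\in\X$ has Fourier support $\mathcal O$, it follows that
\[
 \sum_k\bigl|\wh{\cA^{-1}f}(k)\bigr|\,e^{\rho\varrho(k)}\le N^C\|f\| .
\]
By subadditivity and \eqref{eq:phi}, we have
$\phi(k)\le\phi|_{\mathcal O}+\varrho(k)$. This gives the weighted bound in
\eqref{eq:inverse} for such $f$. Summing over the orbits gives it for all
$f\in\X$.
\end{proof}

\end{document}
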